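\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\finis}{\hfill$\square$\medskip}

\begin{document}

\title{Uniqueness and non-uniqueness for nonlinear Schr\"odinger evolutions on general domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The defocusing, energy-subcritical Schr\"odinger equation with Dirichlet conditions has global solutions of finite energy on every open subset of $\R^N$. We show that they are unique on all such sets if and only if $N\le 2$. In the plane, global well-posedness for every power follows from a Strichartz estimate that holds, with one constant, on all open sets. For every $N\ge3$ and every subcritical power, including the cubic one in $\R^3$, we construct a bounded domain and an initial state with two solutions, both conserving mass and satisfying the energy inequality.
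\end{abstract}

\section{Introduction}
We consider, on an open set $\Omega\subset\R^N$, the initial-value problem
\begin{equation}\label{NLS}
\left\{\begin{array}{rcl}
i\partial_tu+\Delta u&=&|u|^{p-1}u\quad\hbox{in }\Omega,\\
u&=&0\quad\hbox{on }\partial\Omega,\\
u(0)&=&u_0\in H^1_0(\Omega),
\end{array}\right.
\end{equation}
where the power is \emph{subcritical}: $1<p<\infty$ if $N\le2$, and $1<p<\frac{N+2}{N-2}$ if $N\ge3$. The energy is
\[
E(u)=\int_\Omega|\nabla u|^2+\frac2{p+1}\int_\Omega|u|^{p+1}.
\]
Ghoussoub and Moameni \cite[Section 5.1]{GM} obtain solutions on a bounded domain, for $p\le\frac N{N-2}$ and $u_0\in H^2$, as the zeros of a non-negative selfdual functional. Like the compactness method, their principle makes no use of dispersion. Compactness gives, for every $\Omega$ and $u_0$, a solution
\[
u\in L^\infty(\R;H^1_0)\cap W^{1,\infty}(\R;H^{-1}),\qquad \|u(t)\|_2=\|u_0\|_2,\qquad E(u(t))\le E(u_0);
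\]
see \cite[Chapter 3]{Ca}. We call these \emph{energy solutions}. Neither method tells whether the solution is determined by its initial state, that is, whether (\ref{NLS}) defines an evolution at all.

Uniqueness holds on $\R^N$, by the work of Ginibre--Velo \cite{GV} and Kato \cite{Ka}. On a general open set it is elementary for $N=1$. For $N=2$ it is known when $p\le3$, by results of Vladimirov \cite{Vl} and Ogawa \cite{Og} that followed the work of Brezis and Gallouet \cite{BG}. Higher powers in the plane have required a regular boundary: see \cite{An,BSS,OV} for smooth domains, \cite{BFHM} for polygons, and \cite{BGT} for closed manifolds. For the cubic equation on smooth bounded domains of $\R^3$, Planchon \cite{Pl} proved global well-posedness in $H^s$ for $1<s\le3$. Examples of non-uniqueness such as \cite{Ch,Pe} concern generalized solutions far below the energy space. To our knowledge, the question on general open sets has remained open for $N=2$, $p>3$, and for all $p$ when $N\ge3$. We settle all these cases.

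\begin{theorem}\label{main}
Let $N\ge1$ and let $p$ be subcritical. Then (\ref{NLS}) has exactly one energy solution for every open set $\Omega\subset\R^N$ and every $u_0\in H^1_0(\Omega)$ if and only if $N\le2$.
\end{theorem}

The two halves are stated more precisely as Theorems \ref{gwp} and \ref{nonu}. We first describe the main ideas.

\subsection*{(A) A Strichartz estimate that ignores the boundary}
We prove that for every open $\Omega\subset\R^2$ and every $q<\infty$,
\[
\|e^{it\Delta}f\|_{L^q(0,1;L^\infty(\Omega))}\le C_q\|f\|_{H^1_0(\Omega)}.
\]
A rough boundary can trap waves of all frequencies, so no gain is possible for a single dyadic frequency. However, a function of bounded energy in the plane is large at a point only if many frequencies contribute there, and a boundary that traps one frequency also keeps the lower ones away. To make this quantitative, we test each frequency against the sum of the lower ones. The product vanishes to second order on $\partial\Omega$, which lets us use the fundamental solution of the whole plane.

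\subsection*{(B) Boxes, windows and pendulums}
For $N\ge3$, a trapped wave of small energy can have large amplitude, and hence a short nonlinear time scale. We use a chain of shrinking boxes joined by tiny windows. Each box carries two eigenmodes, and the upper mode of one box is tuned to the lower mode of the next. The phase difference across a window then moves like a pendulum, as in the two-mode model of a Josephson junction \cite{SFGS}. The nonlinearity couples consecutive pendulums. We justify this reduction for every energy solution with suitable data, by resonant averaging (compare \cite{HKM}).

\subsection*{(C) A front coming from infinite frequency}
All the pendulums start upright, and their time scales are summable. Each one, when it falls, pushes the next slower one to the same side. Thus the whole chain can fall to the right or to the left, from the same initial state. Chains of nearly closed subsystems were used to move energy to high frequencies in \cite{CKSTT,Tao}. Non-uniqueness issuing from infinite frequency appears, for the Navier--Stokes equations, in \cite{CP}.

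\medskip
Section 2 collects the tools. Section 3 treats planar domains. Section 4 deals with the chain of pendulums, and Section 5 realizes it inside (\ref{NLS}). The last two sections are independent of Section 3.

\section{Basic estimates}
We write $A$ for $-\Delta$ with Dirichlet conditions, $F(z)=|z|^{p-1}z$ and $\ip fg=\int f\bar g$. Functions in $H^1_0$ are extended by zero. Eigenfunctions are taken real and normalized in $L^2$. We have $\im[(F(z+w)-F(z))\bar w]=(|z+w|^{p-1}-|z|^{p-1})\im(z\bar w)$. Distinguishing $|w|\le|z|/2$ from $|w|>|z|/2$ gives
\begin{equation}\label{point}
\big|\im[(F(z+w)-F(z))\bar w]\big|\le C|z|^{p-1}|w|^2+C\,\mathbf 1_{p>2}\,|z||w|^p.
\end{equation}

\subsection*{Two linear estimates}
The first is a theorem of Bourgain and Demeter \cite{BD} on rectangular tori, transferred to boxes by odd reflection. If $B\subset\R^N$ is a box, $q\ge2$ and $s>\max(0,\frac N2-\frac{N+2}q)$, then
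\begin{equation}\label{BD}
\|e^{-itA}f\|_{L^q((0,1)\times B)}\le C\|A^{s/2}f\|_{L^2(B)}.
\end{equation}
The second is a maximal inequality, related to the radial endpoint estimates of \cite{St,Tao0}.

\begin{lemma}\label{max}
Let $1\le R\le L$ and $2\le q<\infty$, and let $J\subset[0,R]$ be a compact interval. Suppose that $b(\xi,r)$, $\partial_\xi b$ and $\partial_\xi^2b$ are continuous and bounded by $1$ on $[\frac14,2]\times J$. Let $g_a$ be finitely many orthogonal functions in $L^2(\R^2)$, scalar or vector valued, with $\sum\|g_a\|_2^2\le1$, and let $\xi_a\in[\frac12,1]$. Then
\[
M(t)=\Big\|\sup_{r\in J}\Big|\sum_aR^{-1/2}b(\xi_a,r)e^{ir\xi_a-it\xi_a^2}g_a\Big|\Big\|_2
\]
satisfies $\big(\frac1L\int_0^LM^q\big)^{1/q}\le CR^{-1/(2q)}$, with an absolute constant $C$.
\end{lemma}

\noindent{\bf Proof:} Fix a real $\chi\in C_c^\infty(\frac14,2)$ equal to $1$ on $[\frac12,1]$, and set
\[
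K_r(t)=\frac1{\pi\sqrt R}\int\chi(\xi)b(\xi,r)e^{ir\xi-it\xi^2}\xi\,d\xi,\qquad g(t)=\sum_ae^{-it\xi_a^2}g_a .
\]
The sum in $M$ is the convolution in time $K_r*g$, and $\|g(t)\|_2\le1$. Let $k(t)=(1+|t|)^{-1/2}$ for $|t|\le4R$, and $k(t)=t^{-2}$ otherwise, so that $\int k\le C\sqrt R$. Van der Corput's lemma, and two integrations by parts when $|t|>4R$, give $|K_r|\le CR^{-1/2}k$. By Minkowski's inequality, $M\le C$.

For a measurable $r:\R\to J$, let $T\varphi(t)=(K_{r(t)}*\varphi)(t)$. By Plancherel's theorem, the kernel of $TT^*$ is
\[
\frac1{\pi R}\int\chi^2\,b(\xi,r(t))\,\overline{b(\xi,r(t'))}\,e^{i(r(t)-r(t'))\xi-i(t-t')\xi^2}\xi\,d\xi .
\]
It is bounded in the same way by $CR^{-1}k(t-t')$. Hence
\[
\big\|\sup_r|K_r*\varphi|\big\|_{L^2(\R)}^2\le CR^{-1/2}\|\varphi\|_{L^2(\R)}^2.
\]
Apply this at each point of $\R^2$ to the restriction of $g$ to $[-4L,5L]$. The rest of $g$ contributes at most $CR^{-1/2}$ to $M$ on $[0,L]$. Therefore $\int_0^LM^2\le CLR^{-1/2}$, and the bound $M\le C$ gives the result. \finis

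\subsection*{The averaged energy of two modes}
Let $N\ge3$. We use affine coordinates $y\in(0,\pi)^N$ on any box, so that its eigenfunctions are multiples of $\prod\sin(k_iy_i)$. The two \emph{principal modes} $e^\pm$ have the indices
\[
k^-=(1,2,1,\dots,1),\qquad k^+=(2,1,1,\dots,1).
\]
On a box of volume one, define for $I^\pm>0$
\[
H(I^-,I^+)=\frac2{p+1}\int_0^{2\pi}\!\!\int\big|\sqrt{I^-}e^-+e^{i\theta}\sqrt{I^+}e^+\big|^{p+1}dx\,\frac{d\theta}{2\pi}.
\]
This function is $C^2$ and symmetric, and it does not depend on the shape of the box. Put $H_1=\partial_\pm H(1,1)$, $H_2=\partial_\pm^2H(1,1)$ and $H_3=\partial_-\partial_+H(1,1)$.

\begin{lemma}\label{twist}
The numbers $H_1,H_2,H_3$ are positive.
\end{lemma}

\noindent{\bf Proof:} For $H_1$, use homogeneity. Let $s=\frac{p+1}2>1$ and $x=J/I\in(0,1)$. The mean over $\theta$ of $|\sqrt I+e^{i\theta}\sqrt J|^{2s}$ is $G=\sum_j\binom sj^2I^{s-j}J^j$, so $G_{JJ}>0$. Termwise differentiation gives
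\[
G_{II}=s(s-1)I^{s-2}\,{}_2F_1(-s,2-s;1;x),\quad
G_{IJ}=s^2(s-1)I^{s-2}\,{}_2F_1(1-s,2-s;2;x).
\]
Both are positive, by Euler's identity ${}_2F_1(a,b;c;x)=(1-x)^{c-a-b}{}_2F_1(c-a,c-b;c;x)$. Since $|e^-|$ and $|e^+|$ are positive and distinct almost everywhere, the lemma follows by integration. \finis

\section{Schr\"odinger evolutions on planar domains}
Here are our results in the plane.

\begin{theorem}\label{str}
For $2\le q<\infty$ there is $C_q$ such that, for every open $\Omega\subset\R^2$ and every $f\in H^1_0(\Omega)$,
\[
\|e^{-itA}f\|_{L^q(0,1;L^\infty(\Omega))}\le C_q\|f\|_{H^1}.
\]
\end{theorem}

\begin{theorem}\label{gwp}
Let $\Omega\subset\R^2$ be open, $1<p<\infty$ and $u_0\in H^1_0(\Omega)$. Then (\ref{NLS}) has a solution $u\in C(\R;H^1_0)$ that conserves mass and energy and belongs to $L^q_{loc}(\R;L^\infty)$ for all $q<\infty$. Moreover:
\begin{enumerate}
\item Every solution in $L^{p+1}(I;H^1_0)$, where $I\ni0$ is a compact interval, coincides with $u$.
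\item Two solutions satisfy $\|u(t)-v(t)\|_2\le e^{C(1+|t|)}\|u_0-v_0\|_2$, where $C$ depends only on $p$ and on a bound for the data in $H^1$. The map $(t,u_0)\mapsto u(t)$ is continuous on $\R\times H^1_0$, with values in $H^1_0$.
\item If $u_0\in D(A)$, then $u\in L^\infty_{loc}(\R;D(A))$.
\end{enumerate}
\end{theorem}

We begin with the key lemma. Its point is that the size of $\eta$ near $x$ does not enter the right-hand side.

\begin{lemma}\label{key}
Let $\Omega\subset\R^2$ be bounded and $k\ge1$. Let $g(t)=e^{-itA}g_0$, where $g_0$ is a combination of eigenfunctions with eigenvalues in $(4^{k-1},4^k]$. Let $\Psi\in L^4(\R^2)$ be radial and supported in the closed unit disc. There are functions $M_0,\dots,M_k\ge0$ with
\[
\|M_l\|_{L^q(0,1)}\le C\,2^{-(k-l)/(2q)}\,\|\Psi\|_4\,2^k\|g_0\|_2\qquad(2\le q<\infty)
\]
such that, for all $t\in[0,1]$, $x\in\R^2$ and $\eta\in H^1_0(\Omega)$,
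\[
\Big|4^k\!\int\Psi(2^k(y-x))\,g(t,y)\,\eta(y)\,dy\Big|\le M_0(t)\|\eta\|_{H^1}+\sum_{l=1}^kM_l(t)\|\nabla\eta\|_{L^2(B(x,2^{-l}))}.
\]
\end{lemma}

\noindent{\bf Proof:} For $\xi\in[\frac14,2]$, let $G_\xi=-\frac i4H_0^{(1)}(\xi|\cdot|)*\Psi$, where $H^{(1)}_0$ is the Hankel function. This is a radial $C^1$ solution of $(\Delta+\xi^2)G_\xi=\Psi$ on $\R^2$. Let $J_1=[0,1]$, and $J_R=[R/2,R]$ for $R=2,4,\dots$. On $J_R$, both $G_\xi(r)$ and $G_\xi'(r)$ have the form
\begin{equation}\label{hankel}
R^{-1/2}b(\xi,r)e^{ir\xi},\qquad |\partial_\xi^jb|\le C\|\Psi\|_4\quad(j\le2).
\end{equation}
For $r\le2$ this follows from H\"older's inequality, since the kernel, its gradient and their $\xi$-derivatives are locally in $L^{4/3}$. For $r\ge2$ it follows because $z^{1/2}e^{-iz}H_\nu^{(1)}(z)$ is a symbol of order zero for $\nu=0,1$.

Write $g(t)=\sum z_a(t)e_a$ with $Ae_a=4^k\xi_a^2e_a$, and put $G_a(y)=G_{\xi_a}(2^k|y-x|)$. For $\varphi\in H^1_0(\Omega)$ we have $G_a\varphi\in H^1_0(\Omega)$. Hence
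\begin{align*}
\int(G_a\nabla e_a-e_a\nabla G_a)\cdot\nabla\varphi
&=\int\nabla e_a\cdot\nabla(G_a\varphi)-\int\nabla G_a\cdot\nabla(e_a\varphi)\\
&=4^k\int\Psi(2^k(y-x))\,e_a\varphi .
\end{align*}
Take $\varphi=\chi\eta$, where the cutoff $\chi$ equals $1$ on $B(x,\frac12)$ and is supported in $B(x,1)$. The integral to be estimated becomes
\[
\int\sum_az_a(t)(G_a\nabla e_a-e_a\nabla G_a)\cdot\nabla(\chi\eta).
\]
Split it into the regions $2^k|y-x|\in J_R$, with $R=2^{k-l}$ and $0\le l\le k$, and use the Cauchy--Schwarz inequality. This gives the required bound with
\[
M_l(t)=C\Big\|\sup_{r\in J_R}\Big|\sum_az_a(t)G_{\xi_a}(r)\nabla e_a\Big|\Big\|_2
+C2^k\Big\|\sup_{r\in J_R}\Big|\sum_az_a(t)G'_{\xi_a}(r)e_a\Big|\Big\|_2,
\]
which depends neither on $x$ nor on $\eta$. Both families $(e_a)$ and $(\nabla e_a)$ are orthogonal. By (\ref{hankel}), Lemma \ref{max} applies in the time variable $4^kt$, with $L=4^k$. \finis

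\noindent{\bf Proof of Theorem \ref{str}:} Suppose first that $\Omega$ is bounded and that $f$ is a finite combination of eigenfunctions, with $\|f\|_{H^1}=1$. Write $u=e^{-itA}f=\sum_{k\ge0}g_k$, where $g_0$ has spectrum in $[0,1]$ and $g_k$ has spectrum in $(4^{k-1},4^k]$. Put
\[
S_j=\sum_{k\le j}g_k,\qquad c_k=2^k\|g_k\|_2 .
\]
The $c_k$ do not depend on $t$. They satisfy $\|\nabla g_k\|_2\le c_k$ and $\sum c_k^2\le C$.

Fix $t$ and $x\in\Omega$. Let $\phi_j$ be the indicator function of $B(x,2^{-j})$ divided by its area, and set
\[
m_j=\int\phi_j|S_j|^2,\qquad D_0=1,\qquad D_l=\|\nabla S_{l-1}\|_{L^2(B(x,2^{-l}))}\quad(l\ge1).
\]
Then $m_0\le C$ and $m_j\to|u(t,x)|^2$. Let $\psi$ be the radial function that vanishes for $r\ge1$ and satisfies $2\pi r\psi'=\min(r^2,1)-\min(4r^2,1)$. It is bounded and non-negative, and $\psi\ge c>0$ for $r\le\frac12$. The function $\psi_j=\psi(2^j(\cdot-x))$ solves $\Delta\psi_j=\phi_j-\phi_{j+1}$. Testing $AS_j$ against $\psi_jS_j\in H^1_0(\Omega)$ gives
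\[
\int(\phi_{j+1}-\phi_j)|S_j|^2=-2\int\psi_j|\nabla S_j|^2+2\re\int\psi_j\bar S_jAS_j .
\]
Consequently,
\begin{equation}\label{step}
m_{j+1}-m_j\le-cD_{j+1}^2+2\sum_{k=0}^j\Big|\int\psi_j\bar S_jAg_k\Big|+2\Big|\int\phi_{j+1}\bar S_jg_{j+1}\Big|+c_{j+1}^2 .
\end{equation}
The integral with $k=0$ is at most $\|\psi_j\|_4\|S_j\|_4\|g_0\|_2\le C2^{-j/2}$. For $1\le k\le j$, apply Lemma \ref{key} to $4^{-k}Ag_k$ and $\eta=\bar S_j$, with $\Psi=\psi(2^{j-k}\cdot)$. Here $\|\Psi\|_4=C2^{-(j-k)/2}$. Apply the lemma also to the last integral, with $k=j+1$. We obtain functions $M_{jkl}(t)$, independent of $x$, for $1\le k\le j+1$ and $0\le l\le k$, with
\[
\|M_{jkl}\|_{L^q(0,1)}\le C2^{-(j-l)/(2q)}c_k .
\]
The factor multiplying $M_{jkl}$ is $\|S_j\|_{H^1}$ if $l=0$, and $\|\nabla S_j\|_{L^2(B(x,2^{-l}))}$ otherwise. In both cases it is at most $\sum_{i=l}^{j+1}(D_i+c_i)$.

Let $Q_i(t)$ be the sum of all $M_{jkl}(t)$ with $l\le i\le j+1$. Summing over $l\le\min(i,k)$ and $j+1\ge\max(i,k)$, we find
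\[
\|Q_i\|_{L^q(0,1)}\le C_q\sum_k2^{-|i-k|/(2q)}c_k,\qquad\hbox{so that}\qquad\sum_i\|Q_i\|_{L^q(0,1)}^2\le C_q .
\]
Now add (\ref{step}) over $j\le J$:
\[
m_{J+1}\le C-c\sum_{i=1}^{J+1}D_i^2+2\sum_{i=0}^{J+1}Q_i(t)(D_i+c_i)\le C+C\sum_iQ_i(t)^2 .
\]
Thus $\|u(t)\|_\infty^2\le C+C\sum Q_i(t)^2$, and we take the norm in $L^{q/2}(0,1)$.

By density, the estimate holds for all $f$ when $\Omega$ is bounded. For general $\Omega$ and $f\in C_c^\infty(\Omega)$, the linear solutions on $\Omega\cap B(0,n)$ are bounded in $L^\infty(\R;H^1_0(\Omega))$. By uniqueness for the linear equation, they converge weakly to $e^{-itA}f$. Lower semi-continuity and density complete the proof. \finis

\noindent{\bf Proof of Theorem \ref{gwp}:} Let $I=[-T,T]$ with $T\le1$, and let $X=L^\infty(I;H^1_0)\cap L^{2p}(I;L^\infty)$. By Theorem \ref{str} and Minkowski's inequality, the Duhamel operator maps $L^1(I;H^1_0)$ into $X$. On the ball of radius $K$ of $X$,
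\[
\|F(u)\|_{L^1H^1}\le C\sqrt T K^p,\qquad\|F(u)-F(v)\|_{L^1L^2}\le C\sqrt TK^{p-1}\|u-v\|_{L^\infty L^2}.
\]
This ball is complete for the distance of $L^\infty L^2$. As in \cite{Ka}, a contraction argument gives a solution, with $K$ and $T$ depending only on $p$ and $\|u_0\|_{H^1}$. Since $F(u)\in L^1H^1_0$, the solution lies in $C(I;H^1_0)$ and in every $L^qL^\infty$ with $q<\infty$.

Mass is conserved by the equation. For the energy, let $R=(1+\ep A)^{-1}$, which is a contraction on $H^1_0$ and on $L^\infty$. Then
\[
\Big|\frac d{dt}E(Ru)\Big|\le2|\ip{\nabla Ru}{\nabla(RF(u)-F(Ru))}|+2|\im\ip{F(Ru)}{RF(u)}| .
\]
For a.e.\ $t$, as $\ep\to0$, we have $Ru\to u$ in $H^1$, while $RF(u)$ and $F(Ru)$ tend to $F(u)$ strongly in $L^2$ and weakly in $H^1$. By dominated convergence, the energy is conserved. The solution is therefore global.

Let $v\in L^{p+1}(I;H^1_0)$ be any solution, and set $w=v-u$. Then $\partial_tw\in L^{(p+1)/p}(I;H^{-1})$, so $\|w\|_2^2$ is absolutely continuous. In the plane, $\|w\|_p^p\le C\|w\|_2^2\|\nabla w\|_2^{p-2}$ for $p>2$. Hence (\ref{point}) gives
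\[
\Big|\frac d{dt}\|w\|_2^2\Big|\le C\big(\|u\|_\infty^{p-1}+\mathbf 1_{p>2}\|u\|_\infty\|\nabla w\|_2^{p-2}\big)\|w\|_2^2 .
\]
The coefficient is integrable. This proves (1) and the estimate in (2). Continuity in $H^1_0$ follows from continuity in $L^2$ and conservation of energy.

If $u_0\in D(A)$, Duhamel's formula gives $\|u(h)-u_0\|_2\le C|h|$. Applying (2) to $u$ and $u(\cdot+h)$, we get $\partial_tu\in L^\infty_{loc}L^2$. The equation then yields (3). \finis

\subsubsection*{Example: The selfdual functional in the plane}
The zeros of the functional that \cite[Section 5.1]{GM} attaches to (\ref{NLS}) are the solutions in $L^{2p}(0,T;H^1_0)$. By Theorem \ref{gwp}, on a planar domain this functional has exactly one minimizer, for every $p$, every $T$ and every $u_0\in H^1_0$.

\section{A chain of inverted pendulums}
In this section $|\cdot|$ is the maximum norm on $\R^2$, and $\sin$ acts on each component. Fix $C_0>0$ and a symmetric $2\times2$ matrix $M$ with positive entries and row sums $1$. Choose positive numbers
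\[
\ep,\quad g,\quad\delta,\quad\eta
\]
in this order, each sufficiently small in terms of $M$, $C_0$ and the preceding ones. Put $S=(1+\frac1g)\log\frac1\delta$. For $k\ge k_0$, let $\omega_k>0$ and $\delta_k$ satisfy
\begin{equation}\label{param}
1+g\le\omega_{k+1}/\omega_k\le1+2g,\qquad\delta\le\delta_k\le2\delta .
\end{equation}
Consider continuous functions $X_k=(X_k^1,X_k^2):[0,2S/\omega_k]\to\R^2$, with the convention $X_{k_0-1}=0$. Suppose that for $t\le S/\omega_k$,
\begin{equation}\label{chain}
\begin{gathered}
X_k(t)=X_k(0)+\omega_k^2\int_0^t(t-t')\big[M\sin X_k+\delta_k(0,\sin X^1_{k+1})+R_k\big]dt'+E_k(t),\\
|R_k|\le C_0\delta(|X_k|+|X_{k-1}|),\qquad|E_k|\le\eta .
\end{gathered}
\end{equation}
The next result requires no information on a pendulum once it has fallen.

\begin{proposition}\label{front}
Suppose that $X_k(0)=0$ for $k_0\le k<K$ and $X_K(0)=2\delta^{3/4}(1,1)$. For each $k\in[k_0,K]$ there is $a_k\in[e^{-S},\delta^{3/4}]$ such that, with $s=\omega_kt$:
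\begin{description}
\item[(i)] $Z_k:=\max_{j\le k}|X_j|\le5a_ke^s$ for $0\le s\le S$;
\item[(ii)] $\frac12a_ke^s\le X_k^1\le2a_ke^s$ whenever $\sqrt\delta\le a_ke^s\le\ep$.
\end{description}
\end{proposition}

\noindent{\bf Proof:} We argue by downward induction on $k$, in the time variable $s=\omega_kt$. Constants depend only on $M$ and $C_0$. Put $f=\delta_k\sin X^1_{k+1}$, so that $|f|\le2\delta$. Since $|M\sin X|\le|X|$ and $\omega_j\le\omega_k$ for $j\le k$,
\[
Z_k(s)\le Z_k(0)+\eta+\int_0^s(s-s')\big[(1+C\delta)Z_k+|f|\big]ds' .
\]
Comparison with the linear equation gives
\begin{equation}\label{upper}
Z_k(s)\le e^{C\delta S}e^s\Big(Z_k(0)+\eta+\frac12\int_0^Se^{-s'}|f|\,ds'\Big).
\end{equation}
Note that $\delta S\to0$ as $\delta\to0$.

Suppose that (i) holds with some $a\ge e^{-S}$. Regard (\ref{chain}) as a linear equation with matrix $M$. As long as $ae^s\le\ep$, the terms $M(\sin X_k-X_k)$, $R_k$ and $E_k$ contribute at most $C(\ep^2+\delta S+\eta e^S)ae^s$ to its solution. Hence, in this range,
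\begin{equation}\label{lin}
|X_k-Y|\le\tfrac1{10}ae^s,\quad\hbox{where }\ Y''=MY+(0,f),\ \ Y(0)=X_k(0),\ \ Y'(0)=0 .
\end{equation}

For $k=K$, take $a=\delta^{3/4}$. Then (\ref{upper}) gives (i). Since $Y^1=2a\cosh s+O(\delta e^s)$, (\ref{lin}) gives (ii).

Now let $k<K$, and put $\Gamma=\omega_{k+1}/\omega_k$. Define $s_1$, $\bar a$ and $a=a_k$ by
\[
a_{k+1}e^{\Gamma s_1}=\ep,\qquad\bar a=\frac{\delta_k\,\ep\,e^{-s_1}}{\Gamma-1},\qquad a=\frac14\int_0^Se^{-s}f\,ds .
\]
By (ii) for $k+1$, the function $f$ is positive on the interval where $\sqrt\delta\le a_{k+1}e^{\Gamma s}\le\ep$. The integral of $e^{-s}f$ over this interval lies in $[\bar a/3,2\bar a]$. Use (i) for $k+1$ before the interval, and $|f|\le\delta_k$ after it. The integral of $e^{-s}|f|$ over the rest of $[0,S]$ is then at most
\[
\big(5(\sqrt\delta/\ep)^{g/2}+2g/\ep\big)\bar a\le\bar a/10 .
\]
Thus $\bar a/20\le a\le\bar a$ and $\int_0^Se^{-s}|f|\le8a$. In particular,
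\[
a\ge\delta\,a_{k+1}^{1/(1+g)}\ge\delta^{1+1/g}=e^{-S},\qquad a\le ae^{s_1}\le2\delta\ep/g\le\delta^{3/4}.
\]
Now (\ref{upper}) gives (i), and in (ii) only times $s\ge s_1$ occur.

Write $Y=y_+(1,1)+y_-(-1,1)$. Then
\[
y_+(s)=\frac12\int_0^s\sinh(s-s')f\,ds'=ae^s+O(\delta).
\]
The second eigenvalue of $M$ lies in $(-1,1)$, and $|f(s')|\le2\delta\min(1,e^{s'-s_1})$. So, for some $\theta\in(0,1)$ depending on $M$ and for $s\ge s_1$,
\[
|y_-(s)|\le C\int_0^se^{\theta(s-s')}|f|\,ds'\le C\delta e^{s-s_1}\le C\frac g\ep\,ae^s .
\]
Together with (\ref{lin}), these two estimates give (ii). \finis

\section{Non-uniqueness in three or more dimensions}

\begin{theorem}\label{nonu}
Let $N\ge3$ and $1<p<\frac{N+2}{N-2}$. There exist a bounded connected open set $\Omega\subset\R^N$ and $u_0\in H^1_0(\Omega)$ for which (\ref{NLS}) has two energy solutions that do not coincide on any interval $[0,T]$, $T>0$.
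\end{theorem}

Throughout, $\vartheta=\frac{(p-1)(N-2)}2\in(0,2)$, and $\sigma>0$ is a small number depending only on $N$ and $p$.

\subsection{The domain}
\paragraph{The model window.} Let $W_*$ be the unit disc of the hyperplane $\{x_N=0\}$. Consider the functions in $\dot H^1(\R^N)$ whose trace vanishes outside $W_*$. Let $Z$ be the one for which $\int\nabla Z\cdot\nabla\varphi=\int_{W_*}\varphi$ for all such functions $\varphi$, and put $c_N=\int_{W_*}Z>0$. On each side $Z$ is the Poisson integral of its trace. Hence $Z=O(|x|^{1-N})$ and $\nabla Z=O(|x|^{-N})$ at infinity.

\paragraph{The boxes.} A box has \emph{shape} $\alpha$ if it is a translate of a dilate of $\prod(0,\pi/\sqrt{\alpha_i})$. Its eigenvalues are proportional to $\sum\alpha_ik_i^2$. We take two shapes $\alpha,\alpha'$, with $\alpha_1>\alpha_2$ and $\alpha_1'>\alpha_2'$, whose $2N$ entries are positive rational multiples of square roots of distinct primes. Their final choice is made at the end of the proof. The products $\alpha_i\alpha_j'$ are algebraic and rationally independent. By Liouville's inequality,
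\begin{equation}\label{dioph}
\Big|\sum_{i,j}q_{ij}\alpha_i\alpha_j'\Big|\ge c\,\big(\max|q_{ij}|\big)^{-C}\qquad\hbox{for integers $q_{ij}$, not all zero.}
\end{equation}

Let $n_0=2k_0-1$ be large. For $n\ge n_0$, the box $B_n$ has shape $\alpha$ if $n$ is even, and shape $\alpha'$ if $n$ is odd. Its principal modes $e_n^\pm$ have eigenvalues $\la_n^-<\la_n^+$, and its size is measured by $r_n=(\la_n^-)^{-1/2}$. The numbers $\Theta_n=\la_n^+/\la_n^->1$ and $V_n=|B_n|r_n^{-N}$ depend only on the shape. We denote them by $\Theta,V$ for $\alpha$ and by $\Theta',V'$ for $\alpha'$. Put
\[
m_n=r_nn^{-3/5},\quad\beta_n=n^{-2/3},\quad\gamma_n=\Big(\frac{m_n^2}{|B_n|}\Big)^{\frac{p-1}2},\quad\mu_n=r_n^{2-\vartheta}n^{-3(p-1)/5}\approx r_n^2\gamma_n,
\]
\[
\kappa_n=\frac{\gamma_n}{m_n^2},\qquad\omega_k=\beta_{2k}\gamma_{2k},\qquad\ell_{2k-1}=\ell_{2k}=\frac{\omega_k^2}{(H_2+H_3)\kappa_{2k}} .
\]

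We start from $r_{n_0}=2^{-n_0}$ and stack the boxes in the direction $x_N$. Given $B_n$, let $x_n$ be the point of its top face with coordinates
\[
y=\big(\tfrac\pi{\sqrt8},\tfrac\pi2,\dots,\tfrac\pi2,\pi\big).
\]
The \emph{window} $W_n$ is the open disc in this face with centre $x_n$ and radius $\rho_nr_n$, where $\rho_n^N=\mu_n^{1-\sigma}$. Let $\partial_\nu$ denote the inward normal derivative, and set
\[
\tau_n=c_N(\rho_nr_n)^N,\quad d_n^+=\partial_\nu e_n^+(x_n)\ne0,\quad\tilde\la_n^+=\la_n^+-\tau_n(d_n^+)^2,\quad\tilde\la_n^-=\la_n^- .
\]
The size of the next box is fixed by the tuning condition
\begin{equation}\label{tune}
\tilde\la_n^++H_1\gamma_n=\tilde\la_{n+1}^-+H_1\gamma_{n+1}.
\end{equation}
The right side decreases from $\infty$ to $0$ as $r_{n+1}$ grows. So $r_{n+1}$ is well defined, and
\begin{equation}\label{ratio}
r_n^2/r_{n+1}^2=\Theta_n+O(\mu_n^{1-\sigma}).
\end{equation}
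Place $B_{n+1}$ so that $x_n$ is the point of its bottom face with $y_2=\frac\pi2+\varsigma_n$ and all other horizontal coordinates equal to $\frac\pi2$. Then $d^-_{n+1}=\partial_\nu e^-_{n+1}(x_n)$ is proportional to $\sin2\varsigma_n$. We choose $\varsigma_n$, with $|\varsigma_n|\approx\beta_n^2\mu_n^\sigma$, so that
\begin{equation}\label{link}
-2\tau_nd_n^+d_{n+1}^-\,m_nm_{n+1}=\ell_n .
\end{equation}

By (\ref{ratio}), the sequences $r_n$ and $\mu_n$ decay exponentially, and $\gamma_n$ grows exponentially. We define
\[
\Omega=\bigcup_{n\ge n_0}(B_n\cup W_n),\qquad u_0=\sum_{n\ge n_0}m_n(e_n^-+e_n^+).
\]
The set $\Omega$ is open, bounded and connected. We call \emph{admissible} any datum obtained from $u_0$ by changing the phases of its coefficients. Since $\sum n^{-6/5}<\infty$, for large $n_0$ all admissible data belong to $H^1_0(\Omega)$ and have energy at most $1$. Also $|\Omega|\le1$.

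\subsection{Reduction to the principal modes}
Let $u$ be any energy solution with an admissible datum. Write
\[
\ip{u(t)}{e_n^\pm}=\sqrt{I_n^\pm}\,e^{-i\varphi_n^\pm},\qquad\psi_n=\varphi_n^+-\varphi_{n+1}^-,\qquad J_n(t)=\ell_n\int_0^t\sin\psi_n,
\]
with continuous phases, and put $J_{n_0-1}=0$. The symbol $o$ refers to $n\to\infty$, uniformly in $n_0\le n$, in $u$ and in $t$.

\begin{proposition}\label{reduce}
For each fixed $L$ and for $0\le t\le L/(\beta_n\gamma_n)$,
\begin{gather*}
I_n^+=m_n^2+J_n+o(\beta_nm_n^2),\qquad I_n^-=m_n^2-J_{n-1}+o(\beta_nm_n^2),\\
\varphi_n^\pm(t)=\varphi_n^\pm(0)+\tilde\la_n^\pm t+\gamma_n\int_0^t\partial_\pm H\Big(\frac{I_n^-}{m_n^2},\frac{I_n^+}{m_n^2}\Big)dt'+o(1).
\end{gather*}
\end{proposition}

Two lemmas are needed. Until the end of the proof we fix $n$ and measure lengths in units of $r_n$, time in units of $r_n^2$, and $u$ in units of $m_nr_n^{-N/2}$. We keep the names of the rescaled objects, and drop the index $n$ from $\mu,\rho,\beta$. Then $B_n$ is a translate of one of two fixed boxes, and
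\begin{equation}\label{scaled}
i\dot u=Au+\mu F(u),\qquad\|\nabla u\|_2\le n^{3/5},\qquad0\le t\le\frac C{\mu\beta}.
\end{equation}

Let $\Lambda=\mu^{-\sigma'}$, and let $P$ be the spectral projection of $A$ on $[0,\Lambda]$. We write $O^*(X)$ for a quantity bounded by $(n\Lambda)^CX$, where $C$ does not depend on $\sigma'$. A quantity is \emph{negligible} if it is $O(e^{-cn})$ for some $c>0$. We take $\sigma'>0$ so small that the terms $O^*(\mu^\sigma)$ below are negligible. Note that $\Lambda^{-1}$ is negligible too.

Only boxes $B_{n'}$ with $|n'-n|\le5$ will occur. The letters $a,b$ label their Dirichlet eigenfunctions $e_a$, with eigenvalues $\la_a\le2\Lambda$. Define
\[
T_{ab}=\sum_j\tau_j\,\partial_\nu e_a(x_j)\,\partial_\nu e_b(x_j)=O^*(\mu^{1-\sigma}),
\]
where the sum runs over the windows $W_j$ adjacent to the box of $a$ and to the box of $b$. The first lemma is a uniform version of the classical expansion for a small aperture.

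\begin{lemma}\label{window}
There is $c_1=c_1(N)>0$ such that, if $v=Pv$ and $\|\nabla v\|_2\le n$, then
\[
\ip{Av}{e_a}=\la_a\ip v{e_a}-\sum_bT_{ab}\ip v{e_b}+O^*(\rho^{N+c_1}).
\]
\end{lemma}

\noindent{\bf Proof:} Green's formula and the Sobolev trace inequality give, for $\varphi\in H^1_0(\Omega)$,
\begin{equation}\label{green}
\int\nabla\varphi\cdot\nabla e_a-\la_a\int\varphi e_a=-\sum_W\int_W\varphi\,\partial_\nu e_a,\qquad\int_W|\varphi|\le C\rho^{N/2}\|\nabla\varphi\|_2,
\end{equation}
where $W$ runs over the windows of the box of $a$.

Put $f=Av$. The heat kernel of $\Omega$ is dominated by that of $\R^N$. Writing $v=e^{-A/\Lambda}e^{A/\Lambda}v$ and using Sobolev's inequality, we get $\|v\|_\infty+\|f\|_\infty=O^*(1)$. In each box $B$, let $v^0$ solve $-\Delta v^0=f$ with zero boundary values. By odd reflection, $\|v^0\|_{C^{1,1/2}(\bar B)}=O^*(1)$.

The function $h=v-v^0$ is harmonic in $B$. It equals $v$ on the windows and vanishes on the rest of $\partial B$. Comparison with half-space Poisson integrals, together with (\ref{green}), shows that $h=O^*(\rho^{N/2})$ at any fixed distance from the windows.

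Fix a window $W=W_j$. Let $\chi$ be a cutoff supported in a small ball of fixed radius about $x_j$, and equal to $1$ on the ball of half that radius. Let $D$ be the sum of the inward normal derivatives of $v^0$ from the two sides of $W$. For $\varphi\in H^1_0(\Omega)$ supported in this ball,
\begin{equation}\label{jump}
\int\nabla h\cdot\nabla\varphi=\int_WD\varphi .
\end{equation}
The choice $\varphi=\chi^2\bar h$ gives $\|\nabla(\chi h)\|_2^2=\re\int_WD\bar h+\int|\nabla\chi|^2|h|^2$. By (\ref{green}), $\|\nabla(\chi h)\|_2=O^*(\rho^{N/2})$. Therefore
\begin{equation}\label{hsmall}
\int_W|v|=O^*(\rho^N),\qquad\|h\|_{L^2(B)}=O^*(\rho^{N/2}).
\end{equation}

Next let $\zeta(x)=\rho'Z((x-x_j)/\rho')$, where $\rho'\approx\rho$ is the radius of $W$. Then $\int_W\zeta=\tau_j$ and $\int\nabla(\chi h)\cdot\nabla\zeta=\int_Wv$. Both $\zeta$ and $\nabla\zeta$ are $O(\rho^N)$ on the support of $\nabla\chi$. Hence
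\[
\int\nabla(\chi h)\cdot\nabla\zeta-\int\nabla h\cdot\nabla(\chi\zeta)=\int h\,(2\nabla\chi\cdot\nabla\zeta+\zeta\Delta\chi)=O^*(\rho^{3N/2}).
\]
Taking $\varphi=\chi\zeta$ in (\ref{jump}), we obtain
\begin{equation}\label{flux}
\int_Wv=\tau_jD(x_j)+O^*(\rho^{N+1/2}).
\end{equation}

It remains to compute $D(x_j)$. Let $Q$ project $L^2(B)$ on the modes of $B$ above $2\Lambda$. Let $\Xi<\infty$ be the supremum of $\|Qv\|_2$ over all $v$ as in the statement. Since $f/\Lambda$ is such a function, $\|Qv^0\|_2\le\|Qf\|_2/(2\Lambda)\le\Xi/2$. By (\ref{hsmall}), $\Xi\le\Xi/2+O^*(\rho^{N/2})$. Thus $Qv^0$ is $O^*(\rho^{N/2})$ in $L^2$ and $O^*(1)$ in $C^{1,1/2}$. By interpolation it is $O^*(\rho^{c_1})$ in $C^1$, for some $c_1\in(0,\frac12]$. Using (\ref{hsmall}) again,
\[
D(x_j)=\sum_b\ip v{e_b}\,\partial_\nu e_b(x_j)+O^*(\rho^{c_1}),
\]
where $b$ runs over the modes of the two boxes adjacent to $W$. Finally, $\partial_\nu e_a=\partial_\nu e_a(x_j)+O^*(\rho)$ on $W$. The lemma follows from (\ref{green}), (\ref{hsmall}) and (\ref{flux}). \finis

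For an integer $l\ge1$, we call the mode of index $lk^+$ in $B_j$ and the mode of index $lk^-$ in $B_{j+1}$ \emph{partners}. The partner of $a$, if there is one, is denoted by $a^*$. The next lemma shows that only the principal partners communicate.

\begin{lemma}\label{normal}
For each mode $a$ of $B_n$ with $\la_a\le\Lambda/4$, there is a Lipschitz function $z_a=\ip u{e_a}+O^*(\mu^\sigma)$ such that
\begin{equation}\label{nf}
i\dot z_a=(\la_a-T_{aa})z_a+\mu\ip{F(u)}{e_a}-f_a+O^*(\mu^{1+\sigma}).
\end{equation}
Here $f_a=T_{aa^*}\ip u{e_{a^*}}$ if $a$ is principal and has a partner, and $f_a=0$ otherwise.
\end{lemma}

\noindent{\bf Proof:} Let $2^*=\frac{2N}{N-2}$. If $\vartheta\ge1$, then $L^{2^*/p}\subset H^{-1}$ and $\|F(u)\|_{H^{-1}}\le n^C$. If $\vartheta<1$, H\"older's inequality on a set of volume at most $r_n^{-N}$ gives $\|F(u)\|_2\le n^Cr_n^{\vartheta-1}\le n^C\mu^{-(1-\vartheta)/(2-\vartheta)}$. In both cases,
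\[
\|F(u)\|_{H^{-1}}\le n^C\mu^{-1/2+c_2},\qquad c_2=c_2(N,p)>0 .
\]
If $\la_a\le\Lambda/2$, then (\ref{green}) with $\varphi=(1-P)e_a$ gives $\|(1-P)e_a\|_{H^1}=O^*(\mu^{(1-\sigma)/2})$.

Put $v_a=\ip{Pu}{e_a}$, apply $P$ to (\ref{scaled}), and use Lemma \ref{window}. If $\sigma$ is small in terms of $c_1$, $c_2$ and $N$, we get
\begin{align}
i\dot v_b&=\la_bv_b+O^*(\mu^{1/2})&&(\la_b\le2\Lambda),\label{crude}\\
i\dot v_a&=\la_av_a-\sum_bT_{ab}v_b+\mu\ip{F(u)}{e_a}+O^*(\mu^{1+\sigma})&&(\la_a\le\Lambda/2).\label{fine}
\end{align}
In the second range we also have $v_a=\ip u{e_a}+O^*(\mu^\sigma)$ and $\ip{F(u)}{e_a}=O^*(1)$.

Distinct modes $a,b$ of one box satisfy $|\la_a-\la_b|\ge\Lambda^{-C}$, by (\ref{dioph}). For modes of indices $k$ in $B_j$ and $k'$ in $B_{j+1}$, the same bound follows from (\ref{dioph}) and (\ref{ratio}), unless
\[
k_i^2(k^-_{i'})^2=(k_i^+)^2(k'_{i'})^2\qquad\hbox{for all }i,i'.
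\]
This exception means exactly that the modes are partners. Define
\[
w_a=v_a-\sum_{b\ne a,a^*}\frac{T_{ab}}{\la_a-\la_b}v_b\qquad(\la_a\le\Lambda/2),
\]
where $b$ runs over the box of $a$ and its neighbours. By (\ref{crude}) and (\ref{fine}),
\begin{equation}\label{first}
i\dot w_a=(\la_a-T_{aa})w_a-T_{aa^*}v_{a^*}+\mu\ip{F(u)}{e_a}+O^*(\mu^{1+\sigma}).
\end{equation}
If $a$ is principal or has no partner, take $z_a=w_a$.

There remain the partners with $l\ge2$. Let $a$ have index $lk^+$ in $B_j$. The normal derivative of $e_a$ vanishes at the centre of the lower window of $B_j$. That of $e_{a^*}$ vanishes at $x_{j+1}$ and is $O^*(\mu^\sigma)$ at $x_j$. Hence, for all $l\ge1$,
\begin{equation}\label{T}
T_{aa}=l^2s_l\,\tau_j(d_j^+)^2,\qquad T_{aa^*}=O^*(\mu),\qquad T_{a^*a^*}=O^*(\mu^{1+\sigma}).
\end{equation}
Here $s_l=0$ for even $l$, and $s_l=\sin^2(l\xi)/\sin^2\xi$ for odd $l$, with $\xi=\pi/\sqrt2$. Since $\sin^2(l\xi)-\sin^2\xi=\sin((l+1)\xi)\sin((l-1)\xi)$, we have $l^2|1-s_l|\ge c$ for $l\ge2$. By (\ref{tune}),
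\[
\Delta_a:=(\la_a-T_{aa})-(\la_{a^*}-T_{a^*a^*})=l^2(1-s_l)\tau_j(d_j^+)^2+O^*(\mu),
\]
so $|\Delta_a|\ge c\mu^{1-\sigma}$. Put $\Delta_{a^*}=-\Delta_a$. For either member $a$ of the pair, take $z_a=w_a-T_{aa^*}w_{a^*}/\Delta_a$. The coefficient $T_{aa^*}/\Delta_a$ is $O^*(\mu^\sigma)$, and (\ref{first}) for $a$ and $a^*$ gives (\ref{nf}) with $f_a=0$. \finis

\noindent{\bf Proof of Proposition \ref{reduce}:} Norms are now taken on $B_n$. Let $z_\pm$ be the functions of Lemma \ref{normal} for the principal modes, and write
\[
Y=\sum_{\la_a\le\Lambda/4}z_ae_a=U+w,\qquad U=z_-e^-+z_+e^+ .
\]

\emph{Step 1: $Y$ approximates $u$.} Multiply $u$ by a cutoff that vanishes near the windows, equals $1$ outside balls of radius $C\rho$ about them, and has gradient bounded in $L^N$. This gives $u'\in H^1_0(B_n)$ with $\|\nabla u'\|_2\le Cn$ and $\|u-u'\|_2\le Cn\rho$. The function $Y$ differs negligibly in $H^1$ from the spectral truncation of $u'$ at $\Lambda/4$. Hence $\|Y\|_{H^1}\le Cn$, and $\|u-Y\|_2$ is negligible. Since $p+1<2^*$, so is $\|u-Y\|_{p+1}$. We may therefore replace $F(u)$ by $F(Y)$, with negligible error, in pairings with $Y$, $w$ or $e^\pm$.

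By (\ref{link}) and (\ref{scaled}), the principal modes satisfy
\begin{equation}\label{force}
|f_\pm|\le C\mu\beta^2n^{3/5},\qquad\int_0^t|f_\pm|\le C\beta n^{3/5}=o(1).
\end{equation}
Since $\ip{F(Y)}Y$ is real, (\ref{nf}) shows that $\|Y\|_2\le C$. In particular, $\|U\|_\infty\le C$.

\emph{Step 2: averaging.} On any time interval $[t_0,t_0+\mu^{-1/4}]$, equation (\ref{nf}) gives
\[
z_a(t)=e^{-i\la_a(t-t_0)}z_a(t_0)+O^*(\mu^{1/2}).
\]
So means over such intervals can be computed along the linear flow of $B_n$, up to negligible errors. Put $\nu=\la^+-\la^-$. We need three such means.

First, let $a$ be a non-principal mode of index $k$. Along the linear flow, $\ip{F(U)}{e_a}\bar z_a$ is the product of $e^{i(\la_a-\la^-)t}$ and a bounded function of period $2\pi/\nu$. For $j\in\Z$, the number $\la_a-\la^--j\nu$ can vanish only if
\[
k_1^2=1+3j,\qquad k_2^2=4-3j,\qquad k_3=\dots=k_N=1 .
\]
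This forces $j\in\{0,1\}$ and $k=k^\pm$, which is excluded. By (\ref{dioph}), the distance from $\la_a-\la^-$ to $\nu\Z$ is at least $\Lambda^{-C}$. Summing a geometric series over the periods, we find that $\ip{F(U)}w$ has negligible mean.

Second, $\ip{F(U)}{e^\pm}\bar z_\pm$ is periodic along the linear flow. By the definition of $H$, its mean is the real number
\begin{equation}\label{mean}
V_n^{-(p-1)/2}\,|z_\pm|^2\,\partial_\pm H(|z_-|^2,|z_+|^2).
\end{equation}

Third, suppose $p>2$. Since $p<2^*$, we can apply (\ref{BD}) with $q=p$ and some $s<1-\frac2p$. The mean of $\|w\|_p^p$ is then at most $n^C\|w\|_2^{p(1-s)}$, where $p(1-s)>2$.

\emph{Step 3: $w$ is negligible.} By (\ref{nf}), $\frac d{dt}\|w\|_2^2$ equals $2\mu\im\ip{F(U+w)}w$, up to $\mu$ times a negligible term. Also $w(0)$ is negligible. Use (\ref{point}) and Step 2, noting that $\mu t\le C/\beta$ and that a last incomplete interval contributes $O^*(\mu^{3/4})$. For some $c>0$ we get
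\[
\|w(t)\|_2^2\le Ce^{-cn}+C\mu\int_0^t\big(\|w\|_2^2+n^C\|w\|_2^{2+c}\big)dt' .
\]
As long as $\|w\|_2\le e^{-\sqrt n}$, Gronwall's lemma gives $\|w\|_2^2\le C\exp(-cn+Cn^{2/3})$. By continuity, this holds on the whole interval.

\emph{Step 4: the principal modes.} We may now replace $F(u)$ by $F(U)$ in the equations for $z_\pm$. We have $\frac d{dt}|z|^2=2\im(i\dot z\bar z)$, and (\ref{mean}) is real. Hence, up to negligible terms,
\[
|z_\pm(t)|^2=1-2\int_0^t\im(f_\pm\bar z_\pm)\,dt' .
\]
By (\ref{force}), $|z_\pm|=1+o(1)$. The same holds in the neighbouring boxes, in their own units, because $L$ is arbitrary. Returning to the original units and using (\ref{link}), we obtain the formulas for $I_n^\pm$.

The derivative of $-\arg z$ is $\re(i\dot z\bar z)/|z|^2$. In it, $f_\pm$ contributes $o(1)$ after integration, by (\ref{force}). By (\ref{T}), the linear frequency in (\ref{nf}) is $\tilde\la^\pm+O^*(\mu^{1+\sigma})$. The nonlinear term is averaged by (\ref{mean}). Since $\mu V_n^{-(p-1)/2}=r_n^2\gamma_n$, the formula for $\varphi_n^\pm$ follows. \finis

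\subsection{The two solutions}
\noindent{\bf Proof of Theorem \ref{nonu}:} On the time interval of Proposition \ref{reduce}, $J_n=O(\beta_nm_n^2)$. Expand $\partial_\pm H$ at $(1,1)$ and use (\ref{tune}). This gives
\[
\psi_n(t)=\psi_n(0)+\int_0^t\big[\kappa_n(H_2J_n-H_3J_{n-1})+\kappa_{n+1}(H_2J_n-H_3J_{n+1})\big]dt'+o(1).
\]
Put $X_k=(-\psi_{2k-1},\psi_{2k})$ for $k\ge k_0$. By the definition of $J_n$ and $\ell_n$, these functions satisfy the equation in (\ref{chain}), with $E_k=o(1)$ and
\[
M=\frac1{H_2+H_3}\begin{pmatrix}H_2&H_3\\H_3&H_2\end{pmatrix},\qquad\delta_k=\frac{H_3\kappa_{2k+1}\ell_{2k+1}}{\omega_k^2},
\]
\[
\omega_k^2R_k=\Big(\kappa_{2k-1}\big(H_2\ell_{2k-1}\sin X_k^1+H_3\ell_{2k-2}\sin X^2_{k-1}\big),\ \kappa_{2k+1}H_2\ell_{2k}\sin X_k^2\Big).
\]
Here $\ell_{n_0-1}=0$. By Lemma \ref{twist}, the matrix $M$ is as required in Section 4, and it depends only on $N$ and $p$.

By (\ref{ratio}), $\omega_{k+1}/\omega_k\to(\Theta\Theta')^{\vartheta/2}$. Likewise, $\delta_k$ and the three coefficients in $R_k$ converge. When $\Theta,\Theta'\le2$, their limits are comparable to $(V/V')^{(p-1)/2}$, with constants depending only on $N$ and $p$. Set $\delta=\frac23\lim\delta_k$. The bound on $R_k$ in (\ref{chain}) then holds for large $k$, with $C_0=C_0(N,p)$.

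We now choose the parameters. First take $\ep$ and $g$ as in Section 4. Next choose $\alpha$ with $\Theta<2$ and $1+g<\Theta^{\vartheta/2}<1+2g$. Then let $\alpha_1'>\alpha_2'$ tend to zero, keeping the other entries of $\alpha'$ fixed. In this limit $\Theta'\to1$ and $V'\to\infty$. So we can fix $\alpha'$ with $1+g<(\Theta\Theta')^{\vartheta/2}<1+2g$ and with $\delta$ as small as Section 4 requires. This determines $S$, and we fix $\eta$. Finally take $n_0$ large. Then (\ref{param}) and (\ref{chain}) hold for all $k\ge k_0$, for every energy solution with an admissible datum.

For $K\ge k_0$, change the phases of the coefficients of $e^+_{2K-1}$ and $e^+_{2K}$ in $u_0$ so that
\[
X_K(0)=\pm2\delta^{3/4}(1,1).
\]
All other $X_k(0)$ remain zero. Let $u^{K,\pm}$ be energy solutions with these data. As $K\to\infty$, the data converge to $u_0$ in $H^1_0$. The solutions are bounded in $L^\infty H^1_0\cap W^{1,\infty}H^{-1}$. Along a subsequence, they converge in $C_{loc}(\R;L^2\cap L^{p+1})$ to energy solutions $u^\pm$ of (\ref{NLS}), both with datum $u_0$.

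Fix $k\ge k_0$ and let $K>k$. Apply Proposition \ref{front} to the chain $X$ of $u^{K,+}$, and to the chain $-X$ of $u^{K,-}$. This gives amplitudes $a_k^+$ and $a_k^-$. Let $t_K\le S/\omega_k$ be the time at which $\max(a_k^+,a_k^-)e^{\omega_kt}=\ep$. Suppose, by symmetry, that $a_k^+\ge a_k^-$. At time $t_K$,
\[
\tfrac\ep2\le X_k^1\le5\ep\quad\hbox{for }u^{K,+},\qquad-5\ep\le X_k^1\le5\sqrt\delta\quad\hbox{for }u^{K,-}.
\]
So, with $n=2k-1$, the two values of
\[
\ip u{e^-_{n+1}}\,\overline{\ip u{e_n^+}}=\sqrt{I_n^+I^-_{n+1}}\;e^{i\psi_n}
\]
at time $t_K$ differ by at least $c\,\ep\,m_nm_{n+1}$. This bound does not depend on $K$. By uniform convergence, $u^+$ and $u^-$ differ at some time in $[0,S/\omega_k]$. Since $\omega_k\to\infty$, the theorem follows. \finis

\noindent{\bf Proof of Theorem \ref{main}:} For $N=1$, use $H^1_0\subset L^\infty$ and Gronwall's lemma. The cases $N=2$ and $N\ge3$ are Theorems \ref{gwp} and \ref{nonu}. \finis

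\begin{remark}\rm
The boundary in Theorem \ref{nonu} is piecewise flat away from one point, but the domain is not Lipschitz, and the datum is not in $H^2$. We do not decide uniqueness on smooth bounded domains for $N\ge3$. Nor do we claim that $u^+$ and $u^-$ satisfy the energy equality.
\end{remark}

\end{document}
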